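\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\Lie}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\A}{\mathbf A}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\ran}{ran}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Adaptive minimax optimality in nonlinear statistical inverse problems via linearization --- a comparison of experiments at the sharp smoothness threshold}
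\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonlinear inverse problems $Y=F(f^\dagger)+\sigma Z$ in Hilbert spaces with Gaussian white noise. Under a higher order tangential cone condition, we prove that such a problem is statistically as hard as its linearization $T$: the data of either model can be randomized into data of the other. The noise level changes by a constant factor globally, and by a factor $1+o(1)$ locally. Minimax rates, sharp local constants, oracle inequalities and the price of adaptation thus carry over between the two models, for all bounded losses at once. The degree of ill-posedness is arbitrary. The only smoothness requirement is a source condition with $\varphi(\lambda_k)\lesssim k^{-\mu}$ for some $\mu>1/4$, where $\lambda_k$ are the eigenvalues of $T^*T$. For mildly ill-posed problems the exponent $1/4$ cannot be lowered, and for $\mu<1/2$ the change of the noise level cannot be avoided. As an application, recovering a Schr\"odinger potential in $H^s$ in dimension $d\le3$ is equivalent in this sense to a linear deconvolution if $s>d/4$, and in general not if $s<d/4$.
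\end{abstract}

\section{Introduction}

We are concerned with statistical inverse problems
\begin{equation}\label{e:nl}
Y=F(f^\dagger)+\sigma Z,
\end{equation}
where $F$ is a nonlinear map from an open subset of a separable Hilbert space $\X$ into a separable Hilbert space $\Y$, and $\sigma>0$ is known. The noise $Z$ is white on $\Y$, so that observing $Y$ means observing its coordinates in an orthonormal basis. Along with \eqref{e:nl} we consider the linear model
\begin{equation}\label{e:lin}
Y=Tf^\dagger+\sigma Z
\end{equation}
with a compact and injective operator $T$, typically a derivative of $F$.

Much is known about \eqref{e:lin}. Minimax risks over source sets are available together with their constants \cite{Pin80}, and can be attained adaptively \cite{CT02}. Li and Werner \cite{LW24} showed that for mildly ill-posed problems a Lepski\u\i-type rule, called SOLIT, adapts to the unknown smoothness without losing a logarithm. For \eqref{e:nl}, such questions are usually settled separately for each method, loss and operator. Examples are stopping rules for Newton methods \cite{BH05,BHM09}, Bayesian and plug-in procedures for PDE models \cite{Ni20,Ni23,KSV24,Wa26}, and pointwise nonlinearities \cite{RS16}. One would like to know whether the linear theory as a whole remains valid for \eqref{e:nl}.

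The natural attempt is to linearize at a preliminary estimator $\hat f$. The tangential cone condition \cite{HNS95} bounds the remainder by a multiple of $\|\hat f-f^\dagger\|\,\|T(\hat f-f^\dagger)\|$. If $f^\dagger$ is approximated by $n$ singular vectors with error $n^{-\mu}$, this product is of order $\sigma n^{1/2-\mu}$ at the optimal $n$. It is negligible against the noise only if $\mu>1/2$. For Sobolev smoothness $s$ in dimension $d$ this reads $s>d/2$, the familiar barrier for asymptotic equivalence \cite{BL96,Nu96,BZ98,Re08}.

In this paper we show that the true threshold is $\mu=1/4$, provided that the noise level may be enlarged slightly. For $\mu>1/4$, data from \eqref{e:nl} at level $\sigma$ can be randomized into data from \eqref{e:lin} at level $L\sigma$, and conversely. On global classes $L$ is a constant (Theorem~\ref{t:glob}). On shrinking neighborhoods $L\to1$, however slowly they shrink (Theorem~\ref{t:loc}). No assumption on the decay of the singular values is made. Moreover, the simulation overestimates probabilities at most by a factor $1+o(1)$ and an additive term smaller than every power of the deterministic convergence rate. This is more than convergence in total variation, and it is what adaptation needs, since the price of adaptation is decided on events of polynomially small probability. Both the threshold and the enlargement of the noise level are necessary (Proposition~\ref{p:sharp}).

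For $\mu<1/2$ the linearization error is much larger than $\sigma$, and it has to be simulated rather than neglected. We estimate it without bias. The resulting estimation error is again too large, but to first order it can be absorbed into the white noise by a flow that preserves the Gaussian measure. What remains is of higher order, and the step can be repeated.

Several ingredients have predecessors. Unbiased estimation of Taylor polynomials at a preliminary estimator goes back to Ibragimov, Nemirovski and Khasminskii \cite{INK86,Ne00}. Their work and that of Koltchinskii and Zhilova \cite{KZ21} concern a single real functional, and the exponent $1/4$ is known from quadratic functionals \cite{INK86,BR88}. Measuring a difference between experiments by additional observations is an idea of Le Cam \cite{LC74}. Lou, Bresler and Pananjady \cite{LBP25} construct kernels that change the mean of a scalar Gaussian variable nonlinearly. Flows on Gaussian spaces were studied in \cite{Cr83}, and norms of tensor flattenings are used in \cite{HP93,MS12}. We are not aware of a published comparison of \eqref{e:nl} and \eqref{e:lin} as experiments at this level of generality.

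The paper is organized as follows. Section~\ref{s:comp} introduces the comparison of experiments and relates it to adaptation. In Section~\ref{s:sim} we construct the randomization. Section~\ref{s:main} contains the main theorems, their consequences and their sharpness. Examples follow in Section~\ref{s:ex}, and open questions in Section~\ref{s:concl}.

\section{Comparison of experiments and adaptation}\label{s:comp}

Let $\lambda_1\ge\lambda_2\ge\dots>0$ be the eigenvalues of $T^*T$, with orthonormal eigenvectors $e_1,e_2,\dots$. For an index function $\varphi$, that is, a continuous and strictly increasing function with $\varphi(0)=0$, the source set is
\[
\W_\varphi(\rho):=\{\varphi(T^*T)g:\|g\|\le\rho\}.
\]
We measure errors against the classical rate for deterministic noise,
\begin{equation}\label{e:omega}
\omega=\omega(\sigma):=\varphi(\alpha'),\qquad\text{where }\sqrt{\alpha'}\,\varphi(\alpha')=\sigma .
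\end{equation}
For small $\sigma$ we have $\omega\ge\sigma$, and $\omega(\sigma)\le\omega(L\sigma)\le L\omega(\sigma)$ for $L\ge1$. If $\varphi(x)=x^\nu$, then $\omega=\sigma^{2\nu/(2\nu+1)}$.

We write $\Pp_{u,\sigma}$ for the law of $u+\sigma Z$. Our comparison is a strengthened form of Le Cam's deficiency \cite{LC86}.

\begin{definition}[Domination]
Let $F_1,F_2:\F\to\Y$. We say that $(F_1,\sigma_1)$ \emph{dominates} $(F_2,\sigma_2)$ on $\F$ with errors $(\eps,\delta)$ if there is a Markov kernel $\K$ such that
\begin{equation}\label{e:dom}
\K\Pp_{F_1(f),\sigma_1}(E)\le(1+\eps)\,\Pp_{F_2(f),\sigma_2}(E)+\delta
\end{equation}
for all $f\in\F$ and all events $E$.
\end{definition}

Integrating \eqref{e:dom} over level sets gives, for every measurable $w\ge0$,
\begin{equation}\label{e:risk}
\int w\,\mathrm d\K\Pp_{F_1(f),\sigma_1}\le(1+\eps)\int w\,\mathrm d\Pp_{F_2(f),\sigma_2}+\delta\sup w .
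\end{equation}
In particular, dominations can be composed. The errors $(\eps_1,\delta_1)$ and $(\eps_2,\delta_2)$ then combine to $(\eps_1+\eps_2+\eps_1\eps_2,\ \delta_1+(1+\eps_1)\delta_2)$.

Inequality \eqref{e:risk} also covers adaptation. Suppose that a family of classes is given, and let $\psi(f)$ be the infimum of the target rates of the classes containing $f$. The price of adaptation in the sense of \cite{LW24} is the minimax risk for the single loss $\|\hat f-f\|^2/\psi(f)$. This loss is large but polynomially bounded, so \eqref{e:risk} is useful as soon as $\delta$ is smaller than every power of the rate.

We use two standard exact randomizations.
\begin{enumerate}
\item[(R1)] If $\sum_i\sigma_i^{-2}=\sigma^{-2}$, then $u+\sigma Z$ can be split into independent copies $u+\sigma_iZ_i$.
\item[(R2)] If $J$ is a known operator with $\|J\|\le L$, then $u+\sigma Z$ can be turned into $Ju+L\sigma Z'$ with white noise $Z'$. Indeed, apply $J$ and add independent Gaussian noise of covariance $\sigma^2(L^2I-JJ^*)$.
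\end{enumerate}
Known shifts of the mean can be removed. Adding an orthogonal summand to $\Y$, on which only noise is observed, changes nothing either.

\section{Nonlinear changes of the mean}\label{s:sim}

In Sections~\ref{ss:tensor}--\ref{ss:poly}, constants $C$ depend only on the degrees of the polynomials involved, on the integer $K$ and on the moment $p\ge2$. They never depend on a dimension.

\subsection{Tensors and Gaussian polynomials}\label{ss:tensor}

Let $S$ be a tensor over finite-dimensional Euclidean spaces with at least two indices. Each partition of the indices into two nonempty groups turns $S$ into a matrix, called a flattening. We write $\|S\|_\flat$ for the largest operator norm of a flattening, and $\|S\|_\HS$ for the Euclidean norm of the entries. The norm $\|\cdot\|_\flat$ is invariant under permutations of the indices. Applying a matrix to one index multiplies it at most by the norm of that matrix. A $j$-linear vector-valued map is regarded as a tensor with $j$ input indices and one output index.

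\begin{lemma}\label{l:tensor}
\begin{enumerate}
\item[(i)] Let $S\cdot S'$ be a contraction along at least one pair of indices, in which both $S$ and $S'$ keep a free index. Then
\[
\|S\cdot S'\|_\flat\le\|S\|_\flat\|S'\|_\flat,\qquad\|S\cdot S'\|_\HS\le\|S\|_\HS\|S'\|_\flat .
\]
\item[(ii)] If $S:(\R^n)^j\to\R^m$ is $j$-linear with norm at most $M$, then
\[
\|S\|_\flat\le Mn^{(j-1)/2},\qquad\|S\|_\HS\le Mn^{j/2},\qquad\|S\|_\HS\le\sqrt m\,\|S\|_\flat .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $(I,J)$ be a partition of the free indices. After exchanging $I$ and $J$ if necessary, $I$ contains an index of $S$ and $J$ contains an index of $S'$. Write $I=I_S\cup I_{S'}$ and $J=J_S\cup J_{S'}$, and let $E$ be the set of contracted indices. The flattening $I\to J$ is the product
\[
(\mathrm{Id}\otimes S'_{E\cup I_{S'}\to J_{S'}})\,(S_{I_S\to J_S\cup E}\otimes\mathrm{Id}),
\]
which gives the first bound. For the second, view $S'$ as a matrix from $E$ to its free indices.

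(ii) Given a partition, choose an input index in the group that does not contain the output index. Fixing the other $j-1$ input indices cuts the flattening into $n^{j-1}$ blocks of norm at most $M$. This gives the first bound. The second follows by summing over basis vectors, and the third by flattening along the output index.
\end{proof}

Let $G=(W_0,W_1,\dots,W_K)$ be standard Gaussian in $\R^m\times(\R^n)^K$, with coordinates $g=(w_0,\dots,w_K)$. We consider vector-valued polynomials $R(x,g)$, where $x\in\R^n$ is a parameter. The \emph{symbol} of $R$ is
\[
\bar R(x,g):=\E R(x,g+G).
\]
The map $R\mapsto\bar R$ is a linear bijection that preserves degrees and commutes with derivatives and translations. Wick's formula \cite[Chapter~3]{Ja97} states that, for scalar polynomials,
\begin{equation}\label{e:wick}
\overline{RR'}=\sum_{i\ge0}\frac1{i!}\,\nabla_g^i\bar R\cdot\nabla_g^i\bar R' .
\end{equation}
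Fix a point $x_0$, which stands for the true parameter, and put
\[
[R]:=\max_{j\ge1}\|\nabla^j\bar R(x_0,0)\|_\flat,\qquad\|R\|_p:=\bigl(\E\|R(x_0,G)\|^p\bigr)^{1/p}.
\]
Here $\nabla$ acts on both $x$ and $g$. From \eqref{e:wick} and hypercontractivity \cite[Chapter~5]{Ja97} we have
\begin{equation}\label{e:L2}
\|R\|_2^2=\sum_{i\ge0}\frac1{i!}\|\nabla_g^i\bar R(x_0,0)\|_\HS^2,\qquad\|R\|_p\le C\|R\|_2 .
\end{equation}
If $R$ takes values in $\R^m$ and is centered, meaning $\bar R(x_0,0)=0$, it follows that
\begin{equation}\label{e:small}
\|R\|_p\le C\sqrt m\,[R].
\end{equation}

\subsection{Flows preserving the noise}

A polynomial $V(x,g)$ with values in $\R^m\times(\R^n)^K$ is called \emph{conservative} if $\langle g,\bar V(x,g)\rangle$ vanishes identically. We write $\Lie_VR:=\sum_iV_i\,\partial_{g_i}R$.

\begin{lemma}\label{l:flow}
Let $V$ be conservative and let $R$ be a polynomial.
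\begin{enumerate}
\item[(i)] $\Lie_VR$ is centered, $[\Lie_VR]\le C[V][R]$, and $\|\Lie_VR\|_2\le C[V]\|R\|_2$.
\item[(ii)] There is a standard Gaussian vector $G^*$, which is a function of $G$ and $x_0$, such that for every $N\ge0$
\[
\Bigl\|R(x_0,G^*)-\sum_{j=0}^N\frac1{j!}\Lie_V^jR\Bigr\|_p\le\|\Lie_V^{N+1}R\|_p .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{e:wick},
\[
\overline{\Lie_VR}=\sum_{i\ge0}\frac1{i!}\,\nabla_g^{i+1}\bar R\cdot\nabla_g^i\bar V .
\]
The contraction runs over $i+1$ pairs of indices and includes the output index of $V$. Differentiate $j\ge0$ times and evaluate at $(x_0,0)$.

Consider a term in which none of the new derivatives falls on $\bar V$. There, all indices of $\nabla_g^i\bar V(x_0,0)$ are contracted against a tensor that is symmetric in them. The symmetrization of $\nabla_g^i\bar V(x_0,0)$ equals $(i+1)^{-1}\nabla_g^{i+1}\langle g,\bar V\rangle$ at $(x_0,0)$, which is zero. So the term vanishes. For $j=0$ this shows that $\Lie_VR$ is centered.

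In every other term $\bar V$ keeps a free index, and $\bar R$ keeps its output index. Lemma~\ref{l:tensor}(i) now gives the first bound and, together with \eqref{e:L2}, the second.

(ii) The symbol of $\langle g,V\rangle-\operatorname{div}_gV$ is $\langle g,\bar V\rangle=0$. By Liouville's theorem, the local flow $\Phi_s$ of $V(x_0,\cdot)$ therefore preserves the standard Gaussian measure wherever it is defined. If $\zeta$ denotes the explosion time of the trajectory started at $G$, then
\[
\E\int_0^{1\wedge\zeta}\|V(x_0,\Phi_sG)\|\,\mathrm ds\le\E\|V(x_0,G)\|<\infty .
\]
An exploding trajectory has infinite length, so $\zeta>1$ almost surely. Thus $\Phi_sG$ is standard Gaussian for every $s\le1$. Put $G^*=\Phi_1G$. Since $\frac{\mathrm d}{\mathrm ds}R\circ\Phi_s=(\Lie_VR)\circ\Phi_s$, the claim follows from Taylor's formula with integral remainder and Minkowski's inequality.
\end{proof}

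The next lemma says that a conditionally centered perturbation of $W_0$ is one component of a conservative field.

\begin{lemma}\label{l:complete}
Let $1\le l\le K$, and let $U$ be an $\R^m$-valued polynomial in $(x,w_0,\dots,w_l)$ whose symbol vanishes for $w_l=0$. Then there is a conservative $V$, depending on the same variables and not on $x_0$, such that $\Lie_Vw_0=U$ and $[V]\le C[U]$.
\end{lemma}

\begin{proof}
Define the matrix-valued polynomial
\[
\Gamma:=\int_0^1(\partial_{w_l}\bar U)(x,w_0,\dots,w_{l-1},sw_l)\,\mathrm ds,
\]
so that $\bar U=\Gamma w_l$. Let $\bar V$ have the component $\Gamma w_l$ along $w_0$, the component $-\Gamma^\top w_0$ along $w_l$, and no others. Then $\langle g,\bar V\rangle=0$ and $\Lie_Vw_0=U$.

Split each index into the blocks $x,w_0,\dots,w_K$. At $(x_0,0)$, the $j$-th derivative of $\Gamma^\top w_0$ is then a sum of boundedly many terms. Each of them is a block of $\nabla^j\bar U(x_0,0)$ with permuted indices, multiplied by a number in $(0,1]$. Hence $[V]\le C[U]$.
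\end{proof}

\subsection{Polynomial means}\label{ss:poly}

We now think of $x+W_1,\dots,x+W_K$ as data, and of $W_0$ as noise generated by the statistician. A polynomial in $(w_0,x+w_1,\dots,x+w_K)$ is called a \emph{statistic}. This property is an invariance under translations, so $R$ is a statistic if and only if $\bar R$ is.

\begin{prop}\label{p:poly}
Let $\psi:\R^n\to\R^m$ be a polynomial and let $K\ge1$. There is a statistic $S$, depending only on $\psi$ and $K$, with the following property. For every $x_0$ at which $[\psi]\le1$, there is a standard Gaussian vector $W_0^*$ in $\R^m$, which is a function of $G$, such that
\[
\|S-\psi(x_0)-W_0^*\|_p\le C\sqrt m\,[\psi]^{K+1}.
\]
\end{prop}

\begin{proof}
Put $\mathcal E(V):=\sum_{j=0}^K\Lie_V^jw_0/j!$. For $l=0,\dots,K$ we construct a statistic $S_l$ and a conservative field $V_l$. Both depend only on $(x,w_0,\dots,w_l)$, have bounded degrees, and are defined without reference to $x_0$. With
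\[
R_l:=\psi(x)+\mathcal E(V_l)-S_l,
\]
they will satisfy
\begin{equation}\label{e:ind}
[V_l]\le C[\psi],\qquad[R_l]\le C[\psi]^{l+1},\qquad R_l\text{ is centered for }l\ge1 .
\end{equation}
We start from $S_0=w_0$ and $V_0=0$, for which $R_0=\psi$.

Given $R_l$, let $Q$ be the polynomial with symbol
\[
\bar Q:=\bar R_l(x+w_{l+1},\,w_0,\,w_1-w_{l+1},\dots,w_l-w_{l+1}).
\]
It is a statistic, because $w_i-w_{l+1}=(x+w_i)-(x+w_{l+1})$. The substitution is linear, has bounded norm and fixes $(x_0,0)$. Hence $U:=Q-R_l$ satisfies $[U]\le C[R_l]$. Its symbol vanishes for $w_{l+1}=0$. Let $V'$ be the field that Lemma~\ref{l:complete} associates with $U$, and set
\[
S_{l+1}:=S_l+Q,\qquad V_{l+1}:=V_l+V'.
\]
Since $\Lie_{V'}w_0=U$, the terms of first order cancel:
\[
R_{l+1}=\mathcal E(V_{l+1})-\mathcal E(V_l)-U=\sum_{j=2}^K\frac1{j!}\bigl(\Lie_{V_l+V'}^j-\Lie_{V_l}^j\bigr)w_0 .
\]
After expanding, each term is a product of at least two of the operators $\Lie_{V_l}$ and $\Lie_{V'}$ applied to $w_0$, and at least one factor is $\Lie_{V'}$. As $[w_0]=1$ and $[V']\le C[\psi]^{l+1}$, Lemma~\ref{l:flow}(i) gives \eqref{e:ind} for $l+1$.

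Finally, take $S=S_K$, and let $W_0^*$ be the first component of the vector $G^*$ from Lemma~\ref{l:flow}(ii) for $V_K$. Then
\[
\|S-\psi(x_0)-W_0^*\|_p\le\|R_K\|_p+\|\Lie_{V_K}^{K+1}w_0\|_p .
\]
By \eqref{e:small}, \eqref{e:ind} and Lemma~\ref{l:flow}(i), both terms are at most $C\sqrt m\,[\psi]^{K+1}$.
\end{proof}

\subsection{Smooth means in infinite dimensions}

In an ill-posed problem, only finitely many coordinates can be estimated well enough for a Taylor expansion. The remaining ones cannot be discarded, but we will need them only linearly.

Let $P$ be an orthogonal projection in $\Y$ of rank $n\ge1$. Let $\sigma,\ell>0$, $\eta\in(0,1)$ and $b\ge1$ satisfy
\begin{equation}\label{e:scale}
\sigma\sqrt n\le\eta\ell,\qquad\ell\le\eta^{-b}\sigma .
\end{equation}
Let $\Theta\subseteq\ran P$. On the $c_0\ell$-neighborhood of $\Theta$ in $\ran P$, let $H$ and $A$ be smooth maps with values in $\Y$ and in the bounded operators on $\Y$, respectively. Assume that
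\begin{equation}\label{e:HA}
\|H^{(j)}\|\le C_j\ell^{1-j},\qquad\|A^{(j)}\|\le C_j\ell^{-j}\qquad\text{for all }j\ge1 .
\end{equation}

\begin{prop}\label{p:smooth}
Let $L\in[1,2]$ satisfy $\|H'(\theta)P+A(\theta)(I-P)\|\le L$ on $\Theta$, and put $\eps:=\eta^{1/10}$. For every $q$ there is $\eta_0>0$, depending only on $q$, $b$, $c_0$ and $(C_j)$, such that for $\eta\le\eta_0$ some Markov kernel $\K$ satisfies
\[
\K\Pp_{\theta+v,\sigma}(E)\le(1+\eps)\,\Pp_{y,(L+\eps)\sigma}(E)+\eta^q
\]
for all events $E$, whenever
\[
\theta\in\Theta,\qquad Pv=0,\qquad\|v\|^2\le\eta\sigma\ell,\qquad\|y-H(\theta)-A(\theta)v\|\le\eta\sigma .
\]
If $A$ is constant, the bound on $\|v\|$ is not needed.
\end{prop}

\begin{proof}
Call an event negligible if its probability is $O(\eta^N)$ for every $N$. If all $L^p$ norms of a random variable are at most $C_pX$, then by Markov's inequality it exceeds $X/\eps$ only on a negligible event.

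Fix integers $k\ge2$ and $K\ge1$ with $8(k+1)\ge10b+10$ and $6(K+1)\ge10bk+8$. By (R1), split the data into $K+3$ auxiliary copies of level $\tau:=\sigma/\eps$ and a main copy of level $\sigma(1-(K+3)\eps^2)^{-1/2}$. Note that
\[
\tau\sqrt n\le\eps^9\ell,\qquad\sqrt n\le\ell/\sigma\le\eps^{-10b}.
\]

Step 1. Expansion. Let $\theta_0$ be the projection of the first auxiliary copy onto $\ran P$. We round it to a fine lattice, which removes all questions of measurability. Outside a negligible event, $\|\theta_0-\theta\|\le\eps^8\ell$. We condition on such a $\theta_0$.

Let $\tilde H$ be the sum of the Taylor terms of $H$ at $\theta_0$ of degrees $2,\dots,k$. Let $\tilde A$ be the sum of those of $A$ of degrees $1,\dots,k$. Put $J:=H'(\theta_0)P+A(\theta_0)(I-P)$. Then
\begin{equation}\label{e:dec}
y=y_0+J(\theta+v)+\tilde H(\theta)+\tilde A(\theta)v+e
\end{equation}
with the known vector $y_0=H(\theta_0)-H'(\theta_0)\theta_0$. Since $\|v\|\le\ell$, or else $A$ is constant, we have
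\[
\|e\|\le\eta\sigma+C\eps^{8(k+1)}\ell\le C\eps^{10}\sigma .
\]
At the point $\theta$, the polynomials $\tilde H$ and $\tilde A$ obey bounds of the form \eqref{e:HA}, and moreover $\|\tilde H'(\theta)\|\le C\eps^8$.

Step 2. The linear term. We have $\|J\|\le L+C\eps^8\le L+\eps^2$. By (R2), the main copy yields $J(\theta+v)+\sigma_1Z_1$ with $\sigma_1^2\le(L^2+C\eps^2)\sigma^2$.

Step 3. The term $\tilde H(\theta)$. The polynomial $\psi(x):=\tilde H(\tau x)/(\eps\sigma)$ takes values in a known space of dimension $m\le Cn^k$. At $x_0=\theta/\tau$, Lemma~\ref{l:tensor}(ii) gives
\[
[\psi]\le C\eps^{-2}\max\{\eps^8,\tau\sqrt n/\ell\}\le C\eps^6 .
\]
Apply Proposition~\ref{p:poly} to the projections of $K$ auxiliary copies, divided by $\tau$. Multiply the statistic by $\eps\sigma$, and add white noise of this level on the orthogonal complement of its range space. By the choice of $K$, we obtain
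\[
\tilde H(\theta)+\eps\sigma Z_2+\Delta_2,\qquad\|\Delta_2\|_p\le C_p\eps^9\sigma,
\]
where $Z_2$ is exactly white noise.

Step 4. The term $\tilde A(\theta)v$. This step is void if $A$ is constant. Otherwise, let $\theta+\tau W$ be the projection of a further copy, and let $W'$ be an independent standard Gaussian vector in $\ran P$. Define
\[
\hat A:=\E_{W'}\,\tilde A(\theta+\tau W+\mathrm i\tau W').
\]
This is a real operator that can be computed from the data. The law of $W+\mathrm iW'$ is invariant under multiplication by complex numbers of modulus one. Hence the symbol of $\hat A$, as a polynomial in $W$, is $\tilde A(\theta+\tau w)$.

Outside a negligible event, $\|\hat A\|\le C\eps^8\le\eps^2$. By (R2), the last copy then yields $\hat Av+\eps\sigma Z'$, with white noise $Z'$ independent of $W$. Up to that event, our output is therefore
\[
\tilde A(\theta)v+\eps\sigma(Z'+U),\qquad U:=\frac{(\hat A-\tilde A(\theta))v}{\eps\sigma}.
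\]
The polynomial $U=U(W)$ is centered. The $j$-th derivative of its symbol at zero is a $j$-linear map of norm at most $C(\tau/\ell)^j\|v\|/(\eps\sigma)$. By Lemma~\ref{l:tensor}(ii) and \eqref{e:L2},
\[
[U]\le C\eps^{-2}\|v\|/\ell,\qquad\|U\|_2\le C\|v\|/\sigma .
\]

Let $W_0$ be the component of $Z'$ in the finite-dimensional span of the values of $U$. Apply Lemma~\ref{l:complete} with $W_1=W$, and then Lemma~\ref{l:flow} with $R=w_0$ and $N=1$. This gives a standard Gaussian $W_0^*$, which is a function of $(W_0,W)$, such that
\[
\|W_0+U-W_0^*\|_p\le\|\Lie_VU\|_p\le C_p[U]\|U\|_2\le C_p\eps^{-2}\frac{\|v\|^2}{\sigma\ell}\le C_p\eps^8 .
\]
So the output equals $\tilde A(\theta)v+\eps\sigma Z_3+\Delta_3$, with white noise $Z_3$ and $\|\Delta_3\|_p\le C_p\eps^9\sigma$. The flow depends on the unknown $\theta$ and $v$, but it enters only the analysis.

Step 5. Removing the remainder. Add $y_0$ and the outputs of Steps 2--4. The noises $Z_1,Z_2,Z_3$ are independent, as they are built from different copies. By \eqref{e:dec}, the sum is $y+\sigma'Z''+\Delta$, where $Z''$ is white noise and $\sigma'^2\le(L^2+C\eps^2)\sigma^2$. Outside a negligible event, $\|\Delta\|\le\eps^7\sigma$.

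Now add independent white noise of level $\sigma''$, where $\sigma'^2+\sigma''^2=(L+\eps)^2\sigma^2$. For small $\eta$ we have $\sigma''\ge\eps\sigma$. Condition on everything except this last noise. The likelihood ratio between the laws with and without the shift $\Delta$ is $\exp(s\xi+s^2/2)$. Here $s=\|\Delta\|/\sigma''\le\eps^6$, and $\xi$ is standard normal under the shifted law. The ratio is at most $1+\eps$ unless $\xi>1/\eps$, which is negligible. Without the shift, the unconditional law is $\Pp_{y,(L+\eps)\sigma}$. Integrating over the conditioning, including $\theta_0$, completes the proof.
\end{proof}

\section{Adaptive minimax rates via linearization}\label{s:main}

We need one assumption on the operator and one on the smoothness.

\begin{assumption}[Nonlinearity]\label{a:F}
The map $F$ is infinitely Fr\'echet differentiable on an open set $\mathcal D\subseteq\X$. There are constants $M_j$ such that, for all $j\ge1$, $f\in\mathcal D$ and $h,x_2,\dots,x_j\in\X$,
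\[
\|F^{(j)}(f)[h,x_2,\dots,x_j]\|\le M_j\,\|Th\|\,\|x_2\|\cdots\|x_j\| .
\]
\end{assumption}

For $j=2$ this is a differential form of the tangential cone condition of \cite{HNS95}. Suppose that $F$ extends holomorphically to a uniform complex neighborhood of $\mathcal D$, on which $\|F'(f)h\|\le M\|Th\|$. Then Assumption~\ref{a:F} follows from Cauchy's estimates.

\begin{assumption}[Smoothness]\label{a:phi}
There is $\mu>1/4$ such that $\varphi(\lambda_k)\le Ck^{-\mu}$ for all $k$.
\end{assumption}

If $\lambda_k\asymp k^{-a}$ and $\varphi(x)=x^\nu$, this means $a\nu>1/4$. If $\lambda_k\asymp\exp(-bk^\vartheta)$, it holds for all polynomial index functions, and for $\varphi(x)=(-\log x)^{-\tau}$ with $\vartheta\tau>1/4$.

\subsection{The local comparison}

\begin{theorem}[Local linearization]\label{t:loc}
Let Assumptions~\ref{a:F} and~\ref{a:phi} hold, where $T=F'(f_0)$ for some $f_0\in\mathcal D$. Put
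\[
\F_r:=\{f:f-f_0\in\W_\varphi(\rho),\ \|f-f_0\|\le r\}.
\]
There are constants $c,C,r_0>0$ with the following property. For every $q$ there is $\sigma_0>0$ such that, for all $\sigma\le\sigma_0$ and $r\le r_0$, with
\[
L:=1+Cr+\omega^c,
\]
$(F,\sigma)$ dominates $(T,L\sigma)$ and $(T,\sigma)$ dominates $(F,L\sigma)$ on $\F_r$, both with errors $(\omega^c,\omega^q)$.
\end{theorem}

\begin{proof}
We may assume that $f_0=0$ and $F(0)=0$. Choose $r_1$ such that the ball of radius $r_1$ lies in $\mathcal D$ and $M_2r_1\le1/2$, and let $r_0\le r_1/2$ be small.

Define the operator $\A(f)$ on $\Y$ by $\A(f)Th=F'(f)h$, and as the identity on $(\ran T)^\perp$. By Assumption~\ref{a:F}, $\A$ is smooth in operator norm, with $\|\A^{(j)}\|\le M_{j+1}$ for $j\ge1$. For $f$ and $x$ in the ball we have
\begin{equation}\label{e:tcc}
\|\A(x)-I\|\le M_2\|x\|,\qquad\|F(f)-F(x)-\A(x)T(f-x)\|\le M_2\|f-x\|\,\|T(f-x)\| .
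\end{equation}

Step 1. The cut-off. Since $\mu>1/4$, we can fix $\kappa$ with
\[
\max\{1,1/(2\mu)\}<\kappa<2 .
\]
Define $\alpha$ by $\sqrt\alpha\,\varphi(\alpha)^\kappa=\sigma$, and put $t:=\varphi(\alpha)$ and $\ell:=\sqrt\alpha$. For small $\sigma$ we have $t\le1$, so the number $\alpha'$ in \eqref{e:omega} is at most $\alpha$. Hence
\begin{equation}\label{e:tomega}
t^2\le t^\kappa=\sigma/\sqrt\alpha\le\omega\le t .
\end{equation}
Let $n$ be the number of eigenvalues $\lambda_k\ge\alpha$. Let $\Pi$ and $P$ be the orthogonal projections onto the spans of $e_1,\dots,e_n$ and of $Te_1,\dots,Te_n$. Then $\|T^{-1}\theta\|\le\|\theta\|/\ell$ on $\ran P$, and every $f\in\F_r$ satisfies
\begin{equation}\label{e:tail}
\|f-\Pi f\|\le\rho t,\qquad\|T(f-\Pi f)\|\le\rho\ell t .
\end{equation}

Assumption~\ref{a:phi} gives $t\le\varphi(\lambda_n)\le Cn^{-\mu}$. Therefore
\[
\sigma\sqrt n/\ell\le Ct^{\kappa-1/(2\mu)},\qquad\ell t^2/\sigma=t^{2-\kappa}.
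\]
Choose $\delta>0$ smaller than both exponents, and put $\eta:=t^\delta$ and $b:=2/\delta$. For small $\sigma$, condition \eqref{e:scale} holds at every noise level in $[\sigma,3\sigma]$. Moreover, a vector $v$ of norm $O(\ell t)$ and an error in $y$ of norm $O(\ell t^2)$ are admissible in Proposition~\ref{p:smooth}.

Step 2. From linear to nonlinear data. Write $Tf=\theta+v$ with $\theta=T\Pi f$. Take $H:=F\circ T^{-1}$ and $A:=\A\circ T^{-1}$, with $c_0=r_1/2$. Then \eqref{e:HA} holds. The operator $H'(\theta)P+A(\theta)(I-P)$ equals $\A(\Pi f)$, whose norm is at most $1+M_2r$. By \eqref{e:tcc} and \eqref{e:tail}, $\|v\|\le\rho\ell t$ and
\[
\|F(f)-H(\theta)-A(\theta)v\|\le M_2\rho^2\ell t^2 .
\]
So Proposition~\ref{p:smooth} applies with $y=F(f)$.

Step 3. Inverting the low frequencies. Consider $N(\theta):=PF(T^{-1}\theta)$ on the convex set $\{\theta\in\ran P:\|T^{-1}\theta\|<r_1\}$. By \eqref{e:tcc}, $\|N'-I\|\le1/2$. Thus $N$ is injective with a $2$-Lipschitz inverse. For $f\in\F_r$, its image contains the ball of radius $r_1\ell/4$ around $N(T\Pi f)$. After rescaling by $\ell$, the inverse function theorem gives $\|(N^{-1})^{(j)}\|\le C_j\ell^{1-j}$. The map $X:=T^{-1}N^{-1}$ then satisfies $\|X^{(j)}\|\le C_j\ell^{-j}$.

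Now put $\theta:=PF(f)$. We have $\|\theta-N(T\Pi f)\|\le M_1\rho\ell t$. For small $\sigma$, the map $X$ is therefore defined on the $r_1\ell/8$-neighborhood of $\theta$. The point $x:=X(\theta)$ satisfies $\|T(x-\Pi f)\|\le C\ell t$, and hence
\[
\|T(f-x)\|\le C\ell t,\qquad\|f-x\|\le Ct .
\]
Let $v:=F(f)-F(x)$. By the definition of $x$ and by \eqref{e:tcc},
\begin{equation}\label{e:inv}
Pv=0,\qquad\|v\|\le C\ell t,\qquad\|Tf-Tx-\A(x)^{-1}v\|\le C\ell t^2 .
\end{equation}

Step 4. From nonlinear to linear data. We apply Proposition~\ref{p:smooth} twice. The mean of the data is $\theta+(I-P)F(f)$. First take
\[
H(\theta):=\theta-(I-P)F(X(\theta)),\qquad A:=I .
\]
As $A$ is constant, no bound on $(I-P)F(f)$ is required. The new mean is $\theta+v$. Then take
\[
H(\theta):=N^{-1}(\theta),\qquad A(\theta):=\A(X(\theta))^{-1}.
\]
By \eqref{e:inv}, this application is admissible with $y=Tf$.

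In both cases \eqref{e:HA} follows from the chain rule. In the first case,
\[
H'(\theta)P+A(I-P)=I-(I-P)(\A(x)-I)(N^{-1})'(\theta)P .
\]
In the second, $(N^{-1})'(\theta)$ and $\A(x)^{-1}$ are within $2M_2\|x\|$ of the identity. So in both cases the relevant norm is at most $1+C\|x\|\le1+Cr+C't$.

Altogether, in either direction the noise level grows by a factor of at most $1+Cr+C't^{\delta/10}$. The errors are $(3t^{\delta/10},\,3t^{\delta q'})$ with arbitrary $q'$. By \eqref{e:tomega}, the theorem holds with any $c<\delta/20$, after adding noise to reach the level $L\sigma$ exactly.
\end{proof}

\subsection{The global comparison}

\begin{theorem}[Global linearization]\label{t:glob}
Let Assumptions~\ref{a:F} and~\ref{a:phi} hold, and let $\F\subseteq\mathcal D\cap\W_\varphi(\rho)$ be closed in $\X$. Suppose that $F$ is injective on $\F$, and that for some $m_0>0$
\[
\|F'(f)h\|\ge m_0\|Th\|\qquad\text{for all }f\in\F,\ h\in\X .
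\]
Then there are $c,L>0$ such that, for every $q$ and all sufficiently small $\sigma$, $(F,\sigma)$ dominates $(T,L\sigma)$ and $(T,\sigma)$ dominates $(F,L\sigma)$ on $\F$, both with errors $(\omega^c,\omega^q)$.
\end{theorem}

\begin{proof}
Enlarge $\Y$ by an infinite-dimensional orthogonal summand. For $f_0\in\F$, the map $F'(f_0)h\mapsto Th$ then extends to an isomorphism $B$ of $\Y$. The map $BF$ satisfies Assumption~\ref{a:F} and has the derivative $T$ at $f_0$. By (R2), $F$ and $BF$ dominate each other exactly, up to constant factors in the noise level. Since $\F-f_0\subseteq\W_\varphi(2\rho)$, Theorem~\ref{t:loc} proves the claim on the intersection of $\F$ with some ball around $f_0$.

The set $\F$ is compact. So it is covered by finitely many of the concentric balls with half the radius. Let $\gamma$ be the smallest of these half radii.

Both $F$ and $T$ are continuous and injective on $\F$. By compactness, a finite-rank projection of either map keeps the images of any two points of $\F$ at distance at least $\gamma$ uniformly apart. Split the data into two copies of level $\sqrt2\sigma$. On the first, a minimum distance estimator over a fine finite net of $\F$ is then within $\gamma$ of $f$, except with probability $O(e^{-c'/\sigma^2})$. It thus identifies one of the full balls that contains $f$. Apply the kernel of that ball to the second copy, and add noise to reach a common level $L\sigma$. As $\omega\ge\sigma$, the additional error is smaller than every power of $\omega$.
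\end{proof}

\subsection{Transfer of risks}

\begin{cor}\label{c:risk}
In the setting of Theorem~\ref{t:loc} or~\ref{t:glob}, fix $q$ and let $\sigma$ be small. Consider any decision problem whose loss, which may depend on $\sigma$, takes values in $[0,\omega^{-q}]$. Let a procedure in one of the models \eqref{e:nl}, \eqref{e:lin} have the risk $\mathcal R(f)$ at level $L\sigma$. Then there is a procedure in the other model at level $\sigma$ whose risk is at most
\[
(1+\omega^c)\,\mathcal R(f)+\omega^q
\]
simultaneously for all $f$ in the class.
\end{cor}

\begin{proof}
Apply the theorem with $2q$ in place of $q$, and use \eqref{e:risk}.
\end{proof}

\begin{remark}[SOLIT for nonlinear problems]\label{r:solit}
Let $\lambda_k\asymp k^{-a}$ with $a>1$. By \cite[Theorem~4.1]{LW24}, Showalter's method tuned by SOLIT has, in the linear model, a mean squared error of order at most
\[
\sigma^{4\nu/(2\nu+1+1/a)}
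\]
on the source sets with index function $x^\nu$, for every $\nu>0$. Let $\F$ satisfy Theorem~\ref{t:glob} with $\varphi(x)=x^{\nu_0}$, where $a\nu_0>1/4$. Apply SOLIT to the randomized data and project the result onto a ball containing $\F$. Since $\omega$ is a power of $\sigma$, this single estimator has the same rates in \eqref{e:nl} on the intersections of $\F$ with all these source sets. No logarithm is lost.
\end{remark}

\begin{remark}[Other consequences]
The corollary holds in both directions and pointwise in $f$. It therefore transfers oracle inequalities, lower bounds and the price of adaptation, on arbitrary subclasses. The loss may refer to a stronger or a weaker norm, to a nonlinear functional, to a test or to a confidence set. For $r\to0$ we have $L\to1$ in Theorem~\ref{t:loc}. So asymptotic constants are preserved too, whenever the linear risk is at least a power of $\omega$ and varies regularly in $\sigma$.
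\end{remark}

\subsection{Sharpness}

We use the following standard computation. Let $\xi_k$ be independent random signs and let $m_k\in\R$. The $\chi^2$-divergence between the law of $(m_k\xi_k+Z_k)_k$ and that of a standard Gaussian vector $(Z_k)_k$ is
\begin{equation}\label{e:chi}
\prod_k\cosh(m_k^2)-1\le\exp\Bigl(\frac12\sum_km_k^4\Bigr)-1 .
\end{equation}

\begin{prop}\label{p:sharp}
Let $\lambda_k\asymp k^{-a}$, $\varphi(x)=x^\nu$ and $\mu:=a\nu$. In each of the following cases there is a map $F$ that satisfies Assumption~\ref{a:F} on the unit ball, with $F'(0)=T$. The sets $\F_r$ are centered at $f_0=0$.
\begin{enumerate}
\item[(i)] If $\mu<1/4$, then for all fixed $L$ and $r$, and for small $\sigma$, no kernel maps $\Pp_{Tf,\sigma}$ to within total variation $1/3$ of $\Pp_{F(f),L\sigma}$ for all $f\in\F_r$.
\item[(ii)] If $\mu<1/2$, the same holds with $L=1$, even for $r=C\sigma^{2\mu/(2\mu+a+1)}$, which is the order of the minimax error.
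\end{enumerate}
\end{prop}

\begin{proof}
Write $f_k=\langle f,e_k\rangle$.

(i) Let $y_0$ be a unit vector orthogonal to $\ran T$, enlarging $\Y$ if necessary, and put
\[
F(f):=Tf+\Bigl(\sum_k\sqrt{\lambda_k}\,f_k^2\Bigr)y_0 .
\]
Assumption~\ref{a:F} follows from the Cauchy--Schwarz inequality. Choose $\beta$ with $2\mu<\beta<\mu+1/4$, and $n$ with $\sigma\asymp n^{-a/2-\beta}$. We test $f=0$ against
\[
f=\gamma n^{-\mu-1/2}\sum_{n<k\le2n}\xi_ke_k,
\]
which lies in $\F_r$ if the constant $\gamma$ is small and $n$ is large. In the nonlinear model, the mean along $y_0$ is of order $n^{-a/2-2\mu}\gg L\sigma$. So there is a test whose errors tend to zero. In the linear model, \eqref{e:chi} applies with $\sum m_k^4\asymp n^{4(\beta-\mu)-1}\to0$. So the two errors of any test add up to at least $1-o(1)$. A kernel as in the statement would give a test with total error $2/3+o(1)$.

(ii) Put $F(f):=(1+f_1)Tf$. Assumption~\ref{a:F} holds because $|h_1|\,\|Tx\|\le\|Th\|\,\|x\|$. Let $n:=\lfloor\gamma\sigma^{-2/(2\mu+a+1)}\rfloor$ with small $\gamma$, and
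\[
f=n^{-\mu}e_1+\sigma\sum_{n<k\le2n}\xi_k\lambda_k^{-1/2}e_k\in\F_r .
\]
Let $\mathrm N$ be the standard normal distribution function. In the nonlinear model, each sign $\xi_k$ can be guessed correctly with probability $\mathrm N(1+n^{-\mu})$, independently over $k$. In the linear model, the signs are independent given the data. So the number of correct guesses of any rule is stochastically at most binomial with parameters $n$ and $\mathrm N(1)$. Since $n^{-\mu}\gg n^{-1/2}$, the probability of at least $n\,\mathrm N(1+n^{-\mu}/2)$ correct guesses tends to one in the first model and to zero in the second.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{The Schr\"odinger equation}

Let $d\le3$, let $\X=\Y=L^2(\mathbb T^d)$ on the torus of volume one, and let $g>0$ be smooth. The task is to recover the potential $f$ from noisy observations of the solution $F(f)=u_f$ of
\[
-\Delta u+fu=g .
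\]
Versions of this problem are studied in \cite{Ni20,Ni23,KSV24,Wa26}. For $s>0$ and $\rho>1$ we take
\[
\F:=\{f:\|(1-\Delta)^{s/2}f\|\le\rho,\ f\ge1/2\},\qquad T:=(1-\Delta)^{-1}.
\]

\begin{theorem}\label{t:schr}
If $s>d/4$, the conclusion of Theorem~\ref{t:glob} holds, with $\omega$ a power of $\sigma$. If $s<d/4$ and $g=1$, it fails for every $L$.
\end{theorem}

\begin{proof}
We have $\lambda_k\asymp k^{-4/d}$, and $\F$ is a closed subset of $\W_\varphi(\rho)$ for $\varphi(x)=x^{s/4}$. So Assumption~\ref{a:phi} holds with $\mu=s/d$ if $s>d/4$.

For $d\le3$, the space $H^2$ is a Banach algebra that embeds compactly into the continuous functions. Hence $D_f:=-\Delta+f:H^2\to L^2$ is a compact perturbation of $1-\Delta$. For $f\in\F$ it is injective, and thus invertible. By compactness of $\F$, the inverses are uniformly bounded on a complex $L^2$-neighborhood of $\F$. There $F$ is holomorphic, with
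\[
F'(f)h=-D_f^{-1}(u_fh).
\]
The transpose $w\mapsto-u_fD_f^{-1}w$ is bounded from $L^2$ to $H^2$. This gives $\|F'(f)h\|\le C\|h\|_{H^{-2}}=C\|Th\|$, and Assumption~\ref{a:F} follows from Cauchy's estimates.

Let $f\in\F$. The Feynman--Kac formula, Jensen's inequality and $\|e^{t\Delta}\|_{L^2\to L^\infty}\le Ct^{-d/4}$ for $t\le1$ show that
\[
u_f\ge\int_0^1e^{-tD_f}g\,\mathrm dt\ge e^{-C\|f\|}\min g .
\]
So the transpose is an isomorphism, uniformly on $\F$, which gives the lower bound on $F'(f)$. The identity $f=(g+\Delta u_f)/u_f$ shows that $F$ is injective. Theorem~\ref{t:glob} applies.

Now let $s<d/4$ and $g=1$. Let $\chi\ne0$ be smooth, supported in the open unit cube, and of integral zero. For signs $\xi_k$ put
\[
u:=1+\gamma N^{-s-2}\sum_{k\in\{0,\dots,N-1\}^d}\xi_k\,\chi(Nx-k),\qquad f:=\frac{1+\Delta u}{u}.
\]
Then $u=u_f$ and $\|f-1\|_{C^j}\le C_j\gamma N^{j-s}$ for all $j\ge0$. By interpolation, $f\in\F$ for small $\gamma$. Integration by parts and Jensen's inequality give
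\[
\int f=\int\frac1u+\int\frac{|\nabla u|^2}{u^2}\ge1+cN^{-2s-2}.
\]
Choose $\beta$ with $2s<\beta<s+d/4$, and $N$ with $\sigma\asymp N^{-2-\beta}$. In the linear model, $\int f=\langle Tf,1\rangle$ is observed with an error of order $L\sigma\ll N^{-2s-2}$. So these potentials can be told apart from $f=1$. In the nonlinear model they cannot, because \eqref{e:chi} applies with $\sum m_k^4\asymp N^{4\beta-4s-d}\to0$.
\end{proof}

For $s>d/4$, Corollary~\ref{c:risk} shows in particular that every functional $\int f\psi$ with $\psi\in H^2$ can be estimated with mean squared error $O(\sigma^2)$. For $s<d/4$, the proof shows that this fails already for $\psi=1$. Remark~\ref{r:solit} gives the adaptive rate $\sigma^{4s'/(2s'+4+d)}$ on the $H^{s'}$-bounded subsets of $\F$, for all $s'\ge s>d/4$.

\subsection{Nonlinear detectors}

Let $T$ be compact and injective on $L^2(\mathbb T^d)$, and bounded from $L^2$ to $L^\infty$. Let $g:\R\to\R$ be smooth with $g'>0$, and put $F(f):=g\circ Tf$. This is a model of the type considered in \cite{RS16}. We have
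\[
F^{(j)}(f)[h,x_2,\dots,x_j]=g^{(j)}(Tf)\,Th\,Tx_2\cdots Tx_j .
\]
Hence Theorem~\ref{t:glob} applies on every source set that satisfies Assumption~\ref{a:phi}. This includes severely ill-posed problems. For the heat semigroup, for instance, it covers the balls of $H^s$ with $s>d/4$.

\section{Conclusion and outlook}\label{s:concl}

Under a tangential cone condition of all orders, a nonlinear statistical inverse problem and its linearization carry the same information, up to a change of the noise level. This holds down to the smoothness $\mu=1/4$, and it is precise enough to preserve adaptive rates and local constants. Results such as those of \cite{LW24} therefore need to be proved in the linear model only.

Several questions are left open. We have not treated the boundary case $\mu=1/4$. Sharpness was shown for polynomially decaying eigenvalues, and for severely ill-posed problems a weaker smoothness assumption may suffice. Our theorems do not cover operators whose derivatives at different points induce inequivalent norms, which is the typical difficulty in conductivity problems. Finally, the randomization uses derivatives of high order, and we make no claim about its numerical performance. It would be interesting to know whether a practical Newton-type method can attain the same risks.

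\begin{thebibliography}{99}
\small
\bibitem{BH05} F.~Bauer and T.~Hohage. A Lepskij-type stopping rule for regularized Newton methods. \emph{Inverse Problems} 21, 2005.
\bibitem{BHM09} F.~Bauer, T.~Hohage and A.~Munk. Iteratively regularized Gauss--Newton method for nonlinear inverse problems with random noise. \emph{SIAM J. Numer. Anal.} 47, 2009.
\bibitem{BR88} P.~J. Bickel and Y.~Ritov. Estimating integrated squared density derivatives: sharp best order of convergence estimates. \emph{Sankhy\=a A} 50, 1988.
\bibitem{BL96} L.~D. Brown and M.~G. Low. Asymptotic equivalence of nonparametric regression and white noise. \emph{Ann. Statist.} 24, 1996.
\bibitem{BZ98} L.~D. Brown and C.-H. Zhang. Asymptotic nonequivalence of nonparametric experiments when the smoothness index is $1/2$. \emph{Ann. Statist.} 26, 1998.
\bibitem{CT02} L.~Cavalier and A.~B. Tsybakov. Sharp adaptation for inverse problems with random noise. \emph{Probab. Theory Related Fields} 123, 2002.
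\bibitem{Cr83} A.~B. Cruzeiro. \'Equations diff\'erentielles sur l'espace de Wiener et formules de Cameron--Martin non-lin\'eaires. \emph{J. Funct. Anal.} 54, 1983.
\bibitem{HP93} U.~Haagerup and G.~Pisier. Bounded linear operators between $C^*$-algebras. \emph{Duke Math. J.} 71, 1993.
\bibitem{HNS95} M.~Hanke, A.~Neubauer and O.~Scherzer. A convergence analysis of the Landweber iteration for nonlinear ill-posed problems. \emph{Numer. Math.} 72, 1995.
\bibitem{INK86} I.~A. Ibragimov, A.~S. Nemirovski and R.~Z. Khasminskii. Some problems on nonparametric estimation in Gaussian white noise. \emph{Theory Probab. Appl.} 31, 1986.
\bibitem{Ja97} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem{KSV24} G.~Koers, B.~Szab\'o and A.~van der Vaart. Linear methods for non-linear inverse problems. Preprint, 2024.
\bibitem{KZ21} V.~Koltchinskii and M.~Zhilova. Efficient estimation of smooth functionals in Gaussian shift models. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021. arXiv:1810.02767.
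\bibitem{LC74} L.~Le Cam. On the information contained in additional observations. \emph{Ann. Statist.} 2, 1974.
\bibitem{LC86} L.~Le Cam. \emph{Asymptotic Methods in Statistical Decision Theory}. Springer, 1986.
\bibitem{LW24} H.~Li and F.~Werner. Adaptive minimax optimality in statistical inverse problems via SOLIT --- Sharp Optimal Lepski\u{\i}-Inspired Tuning. arXiv:2304.10356.
\bibitem{LBP25} M.~Lou, G.~Bresler and A.~Pananjady. Efficient reductions from a Gaussian source with applications to statistical-computational tradeoffs. arXiv:2510.07250.
\bibitem{MS12} J.~A. Mingo and R.~Speicher. Sharp bounds for sums associated to graphs of matrices. \emph{J. Funct. Anal.} 262, 2012.
\bibitem{Ne00} A.~Nemirovski. Topics in non-parametric statistics. In \emph{Lecture Notes in Math.} 1738, Springer, 2000.
\bibitem{Ni20} R.~Nickl. Bernstein--von Mises theorems for statistical inverse problems I: Schr\"odinger equation. \emph{J. Eur. Math. Soc.} 22, 2020.
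\bibitem{Ni23} R.~Nickl. \emph{Bayesian Non-linear Statistical Inverse Problems}. EMS Press, 2023.
\bibitem{Nu96} M.~Nussbaum. Asymptotic equivalence of density estimation and Gaussian white noise. \emph{Ann. Statist.} 24, 1996.
\bibitem{Pin80} M.~S. Pinsker. Optimal filtering of square-integrable signals in Gaussian noise. \emph{Probl. Inf. Transm.} 16, 1980.
\bibitem{RS16} K.~Ray and J.~Schmidt-Hieber. Minimax theory for a class of nonlinear statistical inverse problems. \emph{Inverse Problems} 32, 2016. arXiv:1512.00218.
\bibitem{Re08} M.~Rei{\ss}. Asymptotic equivalence for nonparametric regression with multivariate and random design. \emph{Ann. Statist.} 36, 2008.
\bibitem{Wa26} S.~Wang. Global polynomial-time estimation in statistical nonlinear inverse problems via generalized stability. arXiv:2601.09007.
\end{thebibliography}

\end{document}
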